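\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\J}{\mathcal J}
\newcommand{\X}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wind}{wind}

\title{A proof of the ray-shooting conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every set of $n$ points in $\R^d$ there is a point $p$ such that every ray from $p$ meets at least $(1-o(1))(n/(d+1))^d$ of the $(d-1)$-simplices spanned by the set. The constant is best possible. This is the ray-shooting case of the $k$-centerpoint conjecture of Mustafa, Ray, and Shabbir, and it was known for $d\le2$. We also show that, given $d+1$ finite sets in $\R^d$, some point lies in more than an $e^{-d}$ fraction of the rainbow simplices. This is optimal up to a factor $\sqrt{d+1}$; the previous bound was $2d/((d+1)(d+1)!)$. Both results hold for continuous maps. The proofs apply a semidefinite inequality for densities to a combinatorial encoding of the configuration.
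\end{abstract}

\section{Introduction}

A basic problem in discrete geometry is to find a point that lies deep inside a given finite set $X\subset\R^d$. The centerpoint theorem measures depth with halfspaces, and the first selection lemma measures it with $d$-simplices. Here we measure it with rays. The \emph{ray-shooting depth} $R(p)$ of a point $p$ is the minimum, over all closed rays from $p$, of the number of $d$-element subsets of $X$ whose convex hull meets the ray.

\subsection{Our main results}

Mustafa, Ray, and Shabbir~\cite{MRS15} proposed a family of \emph{$k$-centerpoint conjectures}, which interpolate between the centerpoint theorem ($k=0$) and the first selection lemma ($k=d$). They ask for a point such that every $(d-k)$-dimensional half-flat issuing from it meets about $(n/(d+1))^{k+1}$ of the $k$-simplices spanned by $n$ given points. In asymptotic form, the case $k=d-1$ reads as follows.

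\medskip
\noindent\textbf{Conjecture.} (Ray-shooting conjecture) \emph{For every set of $n$ points in $\R^d$, some point has ray-shooting depth at least $(1-o(1))(n/(d+1))^d$.}
\medskip

We prove this in every dimension. Throughout the paper, $C:=d^2(d+1)$.

\begin{theorem}\label{thm:ray}
For every set of $n>C$ points in $\R^d$ there is a point $p$ with
\[
R(p)\ge\Bigl(\frac{n-C}{d+1}\Bigr)^d .
\]
\end{theorem}

Our second result concerns coloured points. Given $X_0,\dots,X_d\subset\R^d$, a \emph{rainbow simplex} is the convex hull of a tuple in $X_0\times\dots\times X_d$. Rainbow simplices are counted as tuples.

\begin{theorem}\label{thm:rainbow}
For any nonempty finite sets $X_0,\dots,X_d\subset\R^d$, some point lies in at least a fraction
\[
\Bigl(\frac d{d+1}\Bigr)^{d^2}>e^{-d}
\]
of the rainbow simplices.
\end{theorem}

Straightness plays no role. We prove Theorem~\ref{thm:ray} for every continuous map from the $(d-1)$-skeleton of an $(n-1)$-simplex to $\R^d$, and we allow as a ray any image of a straight ray under a homeomorphism of $\R^d$. We prove Theorem~\ref{thm:rainbow} for every continuous map from the join $X_0*\dots*X_d$ to $\R^d$.

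\subsection{Previous work on deep points}

Let $t(p)$ be the number of $(d+1)$-element subsets of $X$ whose convex hull contains $p$. Boros and F\"uredi~\cite{BF} (for $d=2$) and B\'ar\'any~\cite{Bar} proved that $t(p)\ge(c-o(1))\binom n{d+1}$ for some $p$, where $c>0$ depends only on $d$. Gromov~\cite{Gro} obtained $c=2d/((d+1)(d+1)!)$ by a topological method. His bound was refined by Matou\v sek and Wagner~\cite{MW} and, using flag algebras, by Kr\'al', Mach, and Sereni~\cite{KMS}. In the other direction, Bukh, Matou\v sek, and Nivasch~\cite[Theorem 1.3]{BMN} constructed, for each $d\ge2$, sets of $n$ points with
\begin{equation}\label{eq:BMN}
t(p)\le\Bigl(\frac n{d+1}\Bigr)^{d+1}+O(n^d)\qquad\text{for all }p,
\end{equation}
and conjectured that this is tight.

The two notions of depth are related by
\begin{equation}\label{eq:compare}
\frac{n-1}{d+1}\Bigl(R(p)-\binom{n-1}{d-1}\Bigr)\le t(p)\le(n-d)R(p).
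\end{equation}
For the first inequality, shoot a ray from $p$ directly away from each $x\in X\setminus\{p\}$. For the second, note that a ray from $p$ meets a facet of every simplex containing $p$. By \eqref{eq:BMN} and \eqref{eq:compare}, the constant in Theorem~\ref{thm:ray} is best possible. We also see that the ray-shooting conjecture implies the conjecture of~\cite{BMN}, whereas the reverse deduction loses a factor $d+1$.

For $d=1$ the ray-shooting conjecture holds at a median. For $d=2$ it follows from the work of Fox, Gromov, Lafforgue, Naor, and Pach~\cite{FGLNP}; see also~\cite{MRS11}. We know of no earlier proof for any $d\ge3$.

For rainbow simplices, Karasev~\cite{Kar} obtained the fraction $1/(d+1)!$. Jiang~\cite{Jia} improved it to $2d/((d+1)(d+1)!)$, which is optimal for $d\le2$. Theorem~\ref{thm:rainbow} is stronger for every $d\ge3$. Taking each $X_i$ to be the set in \eqref{eq:BMN} shows that the optimal fraction is at most $(d+1)!/(d+1)^{d+1}\le\sqrt{d+1}\,e^{-d}$. Thus the optimal fraction is $e^{-d+O(\log d)}$.

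\subsection{An overview of our strategy}

Our argument has some resemblance to the approach of Balogh, Lidick\'y, and Salazar~\cite{BLS} to Hill's conjecture. They discard the drawing and keep only a combinatorial record of it, subject to local constraints. They then bound a density in that record through the positivity of quadratic forms in densities, following Razborov~\cite{Raz}. Both steps have analogues here. Our record of the configuration, as seen from a point $p$, is a \emph{parity system}. Our quadratic form is the covariance matrix of the events that given vertices belong to a random simplex of the system.

A single parity system can be very sparse, so what we must bound is a maximum over the $d$-parameter family of all $p$. For this reason we apply the semidefinite inequality to the second derivative of the density with respect to vertex weights. After a suitable normalization, it says that at a critical point no eigenvalue is below $-1$, while the trace is at most $-d$. So either there are $d+1$ negative eigenvalues, or equality forces a complete multipartite structure of large density. A $d$-parameter family can be pushed past critical points of the first kind. If all densities were small, we could therefore change the weights until every record became trivial, and this contradicts a degree count. No computer calculations are involved.

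Several ingredients come from elsewhere. Contracting a family of mod $2$ cocycles is Gromov's idea~\cite{Gro,Kar}. Varying vertex weights goes back to Motzkin and Straus~\cite{MS}, and our use of Morse theory follows Milnor~\cite[\S22]{Mil}. The normalization in Section~\ref{sec:model} is related to the Bethe approximation of the permanent~\cite{Von}, and the factor $(d/(d+1))^d$ is familiar from Gurvits's proof of van der Waerden's conjecture~\cite{Gur}.

Section~\ref{sec:parity} introduces parity systems. Section~\ref{sec:reduction} derives both main results from Theorem~\ref{thm:main}, which is proved in Sections~\ref{sec:model}--\ref{sec:proof}.

\section{Densities and parity systems}\label{sec:parity}

\subsection{Weighted facets}

For a finite set $A$, let $\Delta(A)$ be the simplex of probability vectors on $A$. Fix integers $r,m\ge1$ with $r+m=d+1$, and disjoint nonempty finite sets $V_0,V_1,\dots,V_r$ with union $V$. Let $\J$ be the complex whose faces are the subsets of $V$ with at most $m$ elements in $V_0$ and at most one in each other class. A \emph{facet} is a face of dimension $d$. We write it as $(\ba,\sigma)$, where $\ba\in V_1\times\dots\times V_r$ and $\sigma$ is an $m$-element subset of $V_0$. Given weights $u^i$ on $V_i$ and $\mu$ on $V_0$, put
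\[
u^{\ba}=\prod_{i=1}^r u^i_{a_i},\qquad \mu^\sigma=\prod_{v\in\sigma}\mu_v .
\]

\subsection{Parity systems}

Chains have coefficients in $\F$, and homology is reduced. Let $f\colon\J\to\R^d$ be continuous. If the image of a $(d-1)$-cycle $c$ misses $p$, let $\wind(c,p)\in\F$ be the class of $f_*c$ in $\tilde H_{d-1}(\R^d\setminus\{p\})$.

We say that $W\subseteq V$ is \emph{clear of} a set $P\subseteq\R^d$ if no face of dimension less than $d$ inside $W$ has an image meeting $P$. If $W$ is clear of $\{p\}$, define $z(F)=\wind(\partial F,p)$ for the facets $F\subseteq W$. Note that $z(F)=1$ implies $p\in f(F)$.

A \emph{box} is a product $B=\prod_{i=1}^r\{a_i,b_i\}$, where $a_i\ne b_i$ lie in $V_i$. Let $\Diamond_B$ be the octahedral sphere $\{a_1,b_1\}*\dots*\{a_r,b_r\}$, and let $z_B(\sigma)=\sum_{\ba\in B}z(\ba,\sigma)$. The boundaries of the facets in this sum add up to $\Diamond_B*\partial\sigma$, so
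\begin{equation}\label{eq:wind}
z_B(\sigma)=\wind(\Diamond_B*\partial\sigma,p).
\end{equation}
Since $\partial\partial=0$, the following local condition holds for every box $B$ in $W$.
\begin{itemize}
\item[(E)] Each $(m+1)$-element subset of $W\cap V_0$ contains an even number of $m$-element sets $\sigma$ with $z_B(\sigma)=1$.
\end{itemize}
A \emph{parity system on $W$} is any $\F$-valued function on the facets inside $W$ that satisfies (E).

An $\F$-valued function $h$ on the facets of $\J$ is \emph{trivial} if $h=h_1+\dots+h_r$, where $h_i(\ba,\sigma)$ does not depend on $a_i$. Let $\mathcal H$ be the set of trivial functions. Clearly $h_B=0$ for every $h\in\mathcal H$ and every box $B$. We need a converse.

\begin{lemma}\label{lem:trivial}
Let $A_i\subseteq W\cap V_i$ be nonempty for $0\le i\le r$. Suppose that $z_B(\sigma)=0$ for all boxes $B\subseteq A_1\times\dots\times A_r$ and all $\sigma\subseteq A_0$. Then $z$ agrees with a trivial function on the facets inside $A_0\cup\dots\cup A_r$.
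\end{lemma}

\begin{proof}
Extend $z$ by zero and fix $b_i\in A_i$ for $i\ge1$. Let $\ba^I$ be obtained from $\ba$ by replacing $a_i$ with $b_i$ for $i\in I$. The function $h(\ba,\sigma)=\sum_{I\ne\emptyset}z(\ba^I,\sigma)$ is trivial. If $a_i=b_i$ for some $i$, the terms of $(z+h)(\ba,\sigma)$ cancel in pairs. Otherwise they form a sum $z_B(\sigma)$.
\end{proof}

\section{Moving weights: proof of Theorems~\ref{thm:ray} and~\ref{thm:rainbow}}\label{sec:reduction}

Both theorems follow from a selection statement in which the weights on $V_1,\dots,V_r$ may depend on the selected point.

\begin{theorem}\label{thm:main}
Suppose that $|V_0|>C$. Let $f\colon\J\to\R^d$ and $\nu^i\colon\R^d\to\Delta(V_i)$, $1\le i\le r$, be continuous. Then there is a point $p$ such that
\begin{equation}\label{eq:main}
\sum_{(\ba,\sigma)\,:\ p\in f(\ba,\sigma)}\nu(p)^{\ba}\ \ge\ \Theta:=\Bigl(\frac d{d+1}\Bigr)^{dr}\Bigl(\frac{|V_0|-C}m\Bigr)^m .
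\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ray}, assuming Theorem~\ref{thm:main}]
Take $r=1$, $m=d$, and $|V_0|=n$, so that $\Theta=((n-C)/(d+1))^d$. Let $f$ be a continuous map from the $(d-1)$-skeleton of $\Delta(V_0)$ to $\R^d$, and let $K$ be the convex hull of its image. Suppose that from each $p$ there is a ray meeting the images of fewer than $\Theta$ faces of dimension $d-1$.

Given $p\in K$, write such a ray as $g(L)$, where $g$ is a homeomorphism of $\R^d$ and $L$ is a straight ray from $g^{-1}(p)$. Choose $y\ne g^{-1}(p)$ on the opposite straight ray. Extend $f$ over the cone with a new apex $a$ by
\[
f(sa+(1-s)x)=g\bigl(sy+(1-s)g^{-1}(f(x))\bigr).
\]
If $p\in f(a,\sigma)$, then $f(\sigma)$ meets $g(L)$. So $p$ belongs to the open set $O_a$ of points covered by fewer than $\Theta$ facets with apex $a$.

Finitely many of these sets cover $K$. Add one more apex, coned linearly to a point of $K$; its set $O_a$ contains $\R^d\setminus K$. Let $V_1$ be the set of all these apexes, and let $\nu^1$ be a partition of unity subordinate to the sets $O_a$. The left side of \eqref{eq:main} is then less than $\Theta$ for all $p$, a contradiction.
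\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}, assuming Theorem~\ref{thm:main}]
Take $r=d$ and $m=1$. For $i\ge1$ let $V_i=X_i$, and let $\nu^i$ be uniform. Let $V_0$ consist of $N$ copies of each element of $X_0$, and compose the given map with the projection $\J\to X_0*\dots*X_d$. By \eqref{eq:main}, some point lies in at least a fraction $(d/(d+1))^{d^2}(1-C/(N|X_0|))$ of the rainbow simplices. Now let $N\to\infty$.
\end{proof}

\section{A model polynomial}\label{sec:model}

We will divide the density of a parity system by one factor for each of the classes $V_1,\dots,V_r$. This section describes that factor. Let $A$ be a set of size $\ell\ge2$. For $w\in\Delta(A)$ and $q\in\R^A$, write $\bar q_b=1-q_b$ and
\[
M(w,q)=\sum_{a\in A}w_a\prod_{b\ne a}\bar q_b .
\]

\begin{lemma}\label{lem:start}
If $|\supp w|\le d+1$, then $M(w,w)\ge(d/(d+1))^d$.
\end{lemma}

\begin{proof}
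Adding or removing zero coordinates, assume $\ell=d+1$. If $w$ is a vertex, then $M(w,w)=1$. Otherwise the weighted arithmetic--geometric mean inequality gives
\[
M(w,w)=\Bigl(\prod_b\bar w_b\Bigr)\sum_a\frac{w_a}{\bar w_a}\ge\prod_b\bar w_b^{\,\bar w_b}.
\]
The claim follows from the convexity of $x\log x$, since $\sum_b\bar w_b=d$.
\end{proof}

We let $q$ range over the slightly enlarged simplex
\[
\Delta^+(A)=\Bigl\{q:\ \sum_bq_b=1,\ q_b\ge-\alpha\text{ for all }b\Bigr\}.
\]
To choose $\alpha>0$, note that at the vertex $q=\mathbf 1_b$ we have $M=w_b$, and the derivative of $M(w,\cdot)$ in the direction $w-q$ is $(1-w_b)(1-2w_b)$. So either $M\ge1/3$ or this derivative is at least $2/9$. By compactness, we can fix $\alpha$ so small that the following holds for all $w$.
\begin{itemize}
\item[($*$)] If $q\in\Delta^+(A)$ and $q_b\ge1$, then all other coordinates of $q$ are less than $1$, and either $M(w,q)>1/4$ or the derivative in the direction $w-q$ is positive.
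\end{itemize}
Call $q$ \emph{stationary for $w$} if no direction pointing into $\Delta^+(A)$ increases $M(w,\cdot)$ to first order.

\begin{lemma}\label{lem:stat}
Let $q$ be stationary for $w$. Then $M=M(w,q)\ge2^{-\ell}$. Put $\pi_a=w_a\prod_{b\ne a}\bar q_b/M$. Then one of the following holds:
\begin{itemize}
\item[\rm(i)] some $q_b>1$, and $\pi_a<0$ for all $a\in\supp w\setminus\{b\}$;
\item[\rm(ii)] $q=\pi\in\Delta(A)$, and so $q$ is an interior point of $\Delta^+(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
If some $q_b\ge1$, then $M>1/4$ by ($*$). If some $q_b>1$, then (i) holds. So assume that $\bar q\ge0$. Then $M>0$ and $\pi\in\Delta(A)$.

Let $D_b=\partial\log M/\partial\bar q_b$, so that $\bar q_bD_b=1-\pi_b$. Let $I=\{b:q_b>-\alpha\}$. By stationarity there is a number $c$ such that $D_b\ge c$ for all $b$, with equality on $I$. Put $s=\sum_{b\in I}\bar q_b\ge0$. Then
\[
cs=|I|-\sum_{b\in I}\pi_b\ge|I|-1 .
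\]
If $I\ne A$, then $c\le1/(1+\alpha)<1$ and $s<|I|-1$, which is impossible. Hence $I=A$, $c=1$, and $q=\pi$.

It remains to bound $M$ when $q=\pi$ is not a vertex. Solving for $w_a$ and summing gives $M=\prod_a\bar q_a/\sum_aq_a\bar q_a$. If $q_b$ is the largest coordinate, then the denominator is at most $2\bar q_b$, and $\bar q_a\ge1/2$ for $a\ne b$. Thus $M\ge2^{-\ell}$.
\end{proof}

For $\xi\in\R^{\supp w}$ and $\delta\in\R^A$ with $\sum_b\delta_b=0$, let $\mathcal R(\xi,\delta)$ be the second derivative of $\log M(we^{t\xi},q+t\delta)$ at $t=0$. We use the same symbol for a quadratic form and for its bilinear form.

\begin{lemma}\label{lem:hess}
Suppose that {\rm(ii)} holds and $|\supp w|\ge2$. Let $S=\supp q$ and $j=|S|-1$.
\begin{itemize}
\item[\rm(a)] If $j\ge2$, there is a $j$-dimensional space of pairs $(\xi,\delta)$ on which $\mathcal R$ is positive definite, and on which the form $\Var_{a\sim q}(\xi_a)$ has trace $j-1$ with respect to $\mathcal R$.
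\item[\rm(b)] If $j\le1$, then $w_a=M$ for all $a\in S$. Moreover, there are pairs $g,g'$ such that $\mathcal R(g,g)=0$, $\mathcal R(g,g')\ne0$, and the $\xi$-part of $g$ vanishes on $S$.
\end{itemize}
\end{lemma}

\begin{proof}
If $j\ge1$, then all $\bar q_b$ are positive, and so $\supp w=S$.

(a) Let $L$ be the $j$-dimensional space of functions on $S$ with mean zero under $q$, with inner product $\langle\zeta,\zeta'\rangle=\sum_aq_a\zeta_a\zeta'_a$. Define a positive definite operator $K$ on $L$ by
\[
\langle K\zeta,\zeta'\rangle=\sum_{a\in S}\frac{q_a^2}{\bar q_a}\zeta_a\zeta'_a .
\]
An orthonormal basis $(\zeta^k)$ of $L$ satisfies $\sum_k(\zeta^k_a)^2=1/q_a-1=\bar q_a/q_a$. Hence $K$ has trace $\sum_aq_a=1$. Since $j\ge2$, its eigenvalues $\kappa_1,\dots,\kappa_j$ lie in $(0,1)$.

Given $\zeta\in L$, take $\xi=K\zeta-\zeta$ and $\delta_a=-q_a\zeta_a$, with $\delta=0$ outside $S$. Put $\eta_a=q_a\zeta_a/\bar q_a$, and note that $\eta-K\zeta$ is constant on $S$. As $\pi=q$, along this direction $M$ is multiplied by $\sum_aq_ae^{t\xi_a}\prod_{b\in S\setminus\{a\}}(1+t\eta_b)$. Therefore
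\[
\mathcal R(\xi,\delta)=\Var_q(\xi-\eta)-\sum_{b\in S}\bar q_b\eta_b^2=\langle\zeta,\zeta\rangle-\langle K\zeta,\zeta\rangle ,
\]
which is positive definite on $L$. Since $\Var_q(\xi)=\|\zeta-K\zeta\|^2$, the required trace is $\sum_k(1-\kappa_k)=j-1$.

(b) Choose distinct $a,b\in\supp w$ with $b\in S\subseteq\{a,b\}$. Replace $w_a$ by $w_ae^t$, and replace $(q_a,q_b)$ by $(q_a+s,q_b-s)$.

If $j=1$, then $M=w_aq_a+w_bq_b$, and $q=\pi$ gives $w_a=w_b=M$. The substitution multiplies $M$ by $1+(e^t-1)(q_a+s)$. Take $g=\partial_s$ and $g'=\partial_t$.

If $j=0$, then $M=w_b$. The substitution turns $M$ into $w_b(1-s)+w_ae^ts+s(1-s)\sum_{c\ne a,b}w_c$. Take $g=\partial_t$ and $g'=\partial_s$.
\end{proof}

\section{The semidefinite inequality}\label{sec:sdp}

Assume that $|V_i|\ge2$ for $i\ge1$, and let $n=|V|$. Fix $\beta=k/(k+1)$ for a positive integer $k$. Fix also a smooth function $\chi\colon\R\to(0,\infty)$ with $\chi'>0$ and $\chi(x)=x$ for $x\ge2^{-n-1}$.

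Let $z$ be a parity system on a set $W$ that meets every class, and write $W_i=W\cap V_i$. On the product of simplices
\[
\X(W)=\Delta(\mathcal H)\times\Delta(W_0)\times\prod_{i=1}^r\bigl(\Delta(W_i)\times\Delta^+(V_i)\bigr),
\]
with coordinates $\theta,\mu,w^i,q^i$, define
\[
z_\theta(\ba,\sigma)=\sum_{h\,:\ h(\ba,\sigma)\ne z(\ba,\sigma)}\theta_h,\qquad
T=\sum_{(\ba,\sigma)\subseteq W}z_\theta(\ba,\sigma)\,(w^{\ba})^\beta\mu^\sigma,\qquad
\Phi=\frac T{\prod_i\chi(M(w^i,q^i))^\beta}.
\]
Thus $T$ is a weighted density of $z$, in which we may alter $z$ by trivial functions. Since $(z+h)_B=z_B$ for $h\in\mathcal H$,
\begin{equation}\label{eq:box}
z_B(\sigma)=1\quad\text{implies}\quad\sum_{\ba\in B}z_\theta(\ba,\sigma)\ge1 .
\end{equation}

We parametrize each $\Delta(W_i)$, $i\ge1$, by $w_a=x_a^{k+1}/\sum_bx_b^{k+1}$ with $x\in\Delta(W_i)$. This is a homeomorphism that restricts to a diffeomorphism of each open face, and it makes $\Phi$ smooth on all of $\X(W)$. A point is \emph{stationary} if no direction pointing into $\X(W)$ decreases $\Phi$ to first order. Its \emph{index} is the number of negative eigenvalues of the Hessian of $\Phi$ on the open face that contains it.

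\begin{proposition}\label{prop:index}
Every stationary point with $0<\Phi<m^{-m}$ has index at least $d+1$.
\end{proposition}

\begin{proof}
Let $U=\supp\mu$.

\medskip\noindent\emph{First-order conditions.} As $T$ is linear in $\theta$, our $\theta$ minimizes $T$. Since $T>0$, Lemma~\ref{lem:trivial} gives a box $B\subseteq\prod_i\supp w^i$ for which
\[
\Omega=\{\sigma\subseteq U:z_B(\sigma)=1\}
\]
is nonempty. In particular $|\supp w^i|\ge2$ for all $i$.

Each $q^i$ is stationary for $w^i$. By Lemma~\ref{lem:stat}, near our point
\[
\log\Phi=\log T-\beta\sum_i\log M(w^i,q^i).
\]
This expression is invariant under scaling any $w^i$. So we may drop the normalization of $w^i$ and use the coordinates $\log w^i_a$, $a\in\supp w^i$, without changing the index.

Choose a random facet $(\ba,\sigma)$ with probability proportional to its term in $T$. Differentiating in $\log w^i_a$ shows that $\Pr(a_i=a)$ equals the number $\pi_a$ of Lemma~\ref{lem:stat}. This excludes case (i) of that lemma. Differentiating also in $\mu$, we obtain
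\begin{equation}\label{eq:marg}
\Pr(a_i=a)=q^i_a,\qquad \Pr(v\in\sigma)=m\mu_v .
\end{equation}

\medskip\noindent\emph{The Hessian.} Let $Y$ be the space of functions $y$ on $U$ with $\sum_v\mu_vy_v=0$. Keep $\theta$ fixed, and move along $w^ie^{t\xi^i}$, $q^i+t\delta^i$, and $\mu(1+ty)$. By \eqref{eq:marg}, the second derivative of $\log\Phi$ is
\begin{equation}\label{eq:H}
H=\Var\Bigl(\beta\sum_i\xi^i_{a_i}+\sum_{v\in\sigma}y_v\Bigr)-\Bigl(m\sum_v\mu_vy_v^2+\beta\sum_i\mathcal R_i(\xi^i,\delta^i)\Bigr),
\end{equation}
where $\mathcal R_i$ is the form $\mathcal R$ at $(w^i,q^i)$.

Call a class $i\ge1$ \emph{wide} if $j_i:=|\supp q^i|-1\ge2$, and \emph{narrow} otherwise. Let $r'$ be the number of wide classes. Let $E$ be the direct sum of $Y$ and the spaces given by Lemma~\ref{lem:hess}(a) for the wide classes. On $E$ the second bracket in \eqref{eq:H} is an inner product, for which these summands are orthogonal. The variance is positive semidefinite. Hence, with respect to this inner product,
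\begin{equation}\label{eq:psd}
\text{every eigenvalue of $H|_E$ is at least $-1$.}
\end{equation}

We next compute the trace. An orthonormal basis $(y^l)$ of $Y$ satisfies $\sum_ly^l_uy^l_v=[u=v]/(m\mu_v)-1/m$. Each $\sum_{v\in\sigma}y^l_v$ has mean zero, so
\[
\sum_l\Var\Bigl(\sum_{v\in\sigma}y^l_v\Bigr)=\mathbb E\sum_{v\in\sigma}\frac1{m\mu_v}-m=|U|-m .
\]
As $\dim Y=|U|-1$, the summand $Y$ contributes $-(m-1)$ to the trace of $H$. By \eqref{eq:marg} and Lemma~\ref{lem:hess}(a), a wide class contributes $\beta(j_i-1)-j_i$. Thus
\begin{equation}\label{eq:trace}
\operatorname{tr}H|_E=-(m-1)-r'-(1-\beta)\sum_{i\text{ wide}}(j_i-1).
\end{equation}

Each narrow class $i$ supplies one further negative direction. To see this, take $g,g'$ from Lemma~\ref{lem:hess}(b). By \eqref{eq:marg}, the random $a_i$ lies in $\supp q^i$, where the $\xi$-part of $g$ vanishes. So by \eqref{eq:H} we have $H(g,g)=0$ and $H(g,g')\ne0$, and $g$ is $H$-orthogonal to the variables of all other classes. For a suitable sign of $\lambda$, the value of $H$ on $g'+\lambda g$ tends to $-\infty$ as $|\lambda|\to\infty$, while its products with those variables stay fixed. Hence such a vector can be added to any negative definite subspace in those variables.

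It therefore suffices to show that $H|_E$ has at least $m+r'$ negative eigenvalues, for then the index is at least $m+r=d+1$. If $r'>0$, this follows from \eqref{eq:psd} and \eqref{eq:trace}, because $\beta<1$.

\medskip\noindent\emph{The case of equality.} Suppose that $r'=0$ and that $H|_Y$ has at most $m-1$ negative eigenvalues. By \eqref{eq:psd} and \eqref{eq:trace}, it has the eigenvalue $-1$ with multiplicity $m-1$. A basis of this eigenspace gives a map $\phi\colon U\to\R^{m-1}$ whose values span $\R^{m-1}$, with $\sum_v\mu_v\phi(v)=0$. The variance in \eqref{eq:H} vanishes on this eigenspace. By \eqref{eq:box}, each member of $\Omega$ has positive probability, and so
\[
\sum_{v\in\sigma}\phi(v)=0\qquad\text{for all }\sigma\in\Omega .
\]
Let $\sigma\in\Omega$ and $x\in U\setminus\sigma$. By (E), there is $v\in\sigma$ with $\sigma-v+x\in\Omega$, and then $\phi(x)=\phi(v)$. Thus the $m$ vectors $\phi(v)$, $v\in\sigma$, include all values of $\phi$. They span $\R^{m-1}$, so their only linear relation, up to scaling, is that their sum is zero.

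Consequently the fibres of $\phi$ split $U$ into $m$ parts, each of $\mu$-weight $1/m$, and each member of $\Omega$ is a transversal of the parts. Repeating the exchange above shows that every transversal is in $\Omega$. Hence $\sum_{\sigma\in\Omega}\mu^\sigma=m^{-m}$.

Finally, every nonzero term of $T$ has $a_i\in\supp q^i$ for all $i$, and then $w^i_{a_i}=M(w^i,q^i)$ by Lemma~\ref{lem:hess}(b). Using \eqref{eq:box}, we conclude that
\[
\Phi=\sum_{\ba\in\prod_i\supp w^i}\ \sum_{\sigma\subseteq U}z_\theta(\ba,\sigma)\mu^\sigma\ \ge\ \sum_{\sigma\in\Omega}\mu^\sigma=m^{-m},
\]
contrary to our assumption.
\end{proof}

We turn this into a deformation statement with two standard facts~\cite[\S\S3 and 6]{Mil}. Morse functions on a closed manifold are $C^2$-dense. If $a<b$ are regular values of a Morse function $G$, then $\{G\le b\}$ is obtained from $\{G\le a\}$, up to homotopy, by attaching a $\lambda$-cell for each critical point of index $\lambda$ between these levels.

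\begin{proposition}\label{prop:push}
Let $0<\varepsilon<m^{-m}$. Let $\varphi$ be a map from a ball of dimension at most $d$ to $\{\Phi<m^{-m}\}$ that sends the boundary into $\{\Phi<\varepsilon\}$. Then $\varphi$ is homotopic within $\{\Phi<m^{-m}\}$, relative to the boundary, to a map into $\{\Phi<\varepsilon\}$.
\end{proposition}

\begin{proof}
In each factor of $\X(W)$, write the barycentric coordinates as $|y_v|^2$ with $y_v\in\R^{d+1}$. This gives a smooth map from a product of spheres onto $\X(W)$, which has a continuous section. Let $F$ be the pullback of $\Phi$. It suffices to deform the lift of $\varphi$.

A critical point of $F$ lies over a critical point of $\Phi$ on an open face. If the latter is not stationary, then $\Phi$ decreases to first order towards some vertex $v$ of a factor, and the $d+1$ coordinates of $y_v$ span a negative definite subspace for the Hessian of $F$. If it is stationary, we restrict each nonzero $y_v$ to the line it spans and keep the other $y_v$ zero. This submanifold is locally diffeomorphic to the face, so Proposition~\ref{prop:index} applies. Thus all critical points with $0<F<c:=m^{-m}$ have index at least $d+1$.

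Choose $\gamma>0$ with $4\gamma<\min(\varepsilon,c-\varepsilon)$, so small that $\Phi\circ\varphi<c-4\gamma$ on the ball and $\Phi\circ\varphi<\varepsilon-4\gamma$ on its boundary. Take a Morse function $G$ with $|G-F|<\gamma$, so $C^2$-close to $F$ that its critical points in $\{\gamma\le F\le c-\gamma\}$ have index at least $d+1$. Choose regular values $a\in(\varepsilon-2\gamma,\varepsilon-\gamma)$ and $b\in(c-3\gamma,c-2\gamma)$. The pair $(\{G\le b\},\{G\le a\})$ is then $d$-connected. The lift of $\varphi$ maps the ball and its boundary into this pair, and the pair is contained in $(\{F<c\},\{F<\varepsilon\})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The left side of \eqref{eq:main} is upper semicontinuous with compact support, so it attains its maximum. Suppose that this maximum is less than some $\Theta'<\Theta$. Choose an integer $N>C$, and then $\beta=k/(k+1)$, such that
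\begin{equation}\label{eq:choice}
\Theta''\Bigl[(d+1)^{1-\beta}\Bigl(\frac{d+1}d\Bigr)^{d\beta}\Bigr]^r<m^{-m},
\qquad\text{where}\quad
\Theta''=\frac{\Theta'}{(1-C/N)^r(|V_0|-C)^m}.
\end{equation}
Replace each element of $V_1,\dots,V_r$ by $N$ copies that share its weight equally, and compose $f$ with the projection. This does not change the left side of \eqref{eq:main}, and now $\nu^i_a\le1/N$ everywhere. Let $n=|V|$, and let $Q\subset\R^d$ be a $d$-simplex containing $f(\J)$ in its interior.

\medskip\noindent\emph{Step 1: general position.} By compactness, the strict bound $\Theta'$ survives any sufficiently small uniform perturbation of $f$. We use this to arrange that no $d+1$ pairwise disjoint faces of dimension less than $d$ have images with a common point.

Approximate $f$ by a polynomial map $f_0$ on $\Delta(V)$, and consider $f_0(x)+\sum_vx_v\gamma_v$ with $\gamma_v\in\R^d$. Suppose that the relative interiors of $d+1$ such faces have a common image point. Then one vector $\gamma_v$ from each face is a smooth function of that point, its $d+1$ preimages, and the remaining vectors. These data have at most $d+(d+1)(d-1)+d(n-d-1)=dn-1$ parameters. So almost every small choice of the $\gamma_v$ works.

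Given $p$, take a maximal family of pairwise disjoint faces of dimension less than $d$ whose images contain $p$. Their union has at most $d^2$ vertices, and its complement is clear of a neighbourhood of $p$. So we can triangulate $Q$ so finely that, for each vertex $x$, some set $V\setminus Z_x$ with $|Z_x|\le d^2$ is clear of the closed star of $x$.

Pass to the barycentric subdivision. For a simplex $\tau$ given by a chain $\tau_0\subset\dots\subset\tau_l$, put $W_\tau=V\setminus\bigcup_{x\in\tau_0}Z_x$. Then $|V\setminus W_\tau|\le C$, the set $W_\tau$ is clear of $\tau$, and $W_\rho\subseteq W_\tau$ whenever $\rho$ is a face of $\tau$. All points of $\tau$ define the same parity system $z_\tau$ on $W_\tau$, and $z_\tau$ restricts to $z_\rho$. Hence the functions $\Phi_\tau$ of Section~\ref{sec:sdp} satisfy $\Phi_\tau|_{\X(W_\rho)}=\Phi_\rho$.

\medskip\noindent\emph{Step 2: initial weights.} For $p$ in the relative interior of $\tau$, and weights supported in $W_\tau$, let
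\[
T_p(u,\mu)=\sum_{(\ba,\sigma)\subseteq W_\tau}z_\tau(\ba,\sigma)u^{\ba}\mu^\sigma .
\]
For each vertex $x$ of the triangulation, condition $\nu^i(p)$ on $W_x$, and take the uniform distribution on $W_x\cap V_0$. Average these using the barycentric coordinates of $p$. We obtain continuous probability vectors $u^i(p)$ and $\mu(p)$, supported in $W_\tau$ for $p\in\tau$. They satisfy $u^i_a\le\nu^i_a/(1-C/N)$ and $\mu_v\le1/(|V_0|-C)$. Therefore
\begin{equation}\label{eq:init}
T_p(u(p),\mu(p))<\Theta''\qquad\text{for all }p\in Q .
\end{equation}

For $i=1,\dots,r$ in turn, we now reduce the support of $u^i(p)$ to at most $d+1$ elements. For $a\in V_i$, let $O_a$ be the set of points $p$ such that $a\in W_\tau$, where $\tau$ contains $p$ in its relative interior, and such that \eqref{eq:init} holds at $p$ with $u^i(p)$ replaced by $\mathbf 1_a$. By the compatibility of the systems $z_\tau$, the sets $O_a$ are open in $Q$. They cover $Q$, since $T_p$ is linear in $u^i$. As $Q$ has dimension $d$, there is a subordinate partition of unity with at most $d+1$ nonzero terms at each point. Take it as the new $u^i$. By linearity, \eqref{eq:init} still holds.

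Let $w^i(p)$ be the probability vector proportional to $u^i(p)^{1/\beta}$. Then $(w^i_a)^\beta\le(d+1)^{1-\beta}u^i_a$, by H\"older's inequality. Put $q^i=w^i$, and concentrate $\theta$ on the zero function. By Lemma~\ref{lem:start}, \eqref{eq:choice}, and \eqref{eq:init}, we have a continuous map $s_0\colon Q\to\X(V)$ with
\[
s_0(\tau)\subseteq\{\Phi_\tau<m^{-m}\}\subseteq\X(W_\tau)\qquad\text{for all }\tau .
\]

\medskip\noindent\emph{Step 3: deformation.} Fix $\varepsilon\in(0,m^{-m})$ so small that $\Phi_\tau<\varepsilon$ implies $T<(2n)^{-(d+1)}$, for every $\tau$. We construct a homotopy $(s_t)_{0\le t\le1}$ with
\[
s_t(\tau)\subseteq\{\Phi_\tau<m^{-m}\},\qquad s_1(\tau)\subseteq\{\Phi_\tau<\varepsilon\},
\]
by induction on $\dim\tau$. When we reach $\tau$, the homotopy is already defined on $(\tau\times\{0\})\cup(\partial\tau\times[0,1])$. This is a ball of dimension $\dim\tau\le d$, and its boundary $\partial\tau\times\{1\}$ is sent into $\{\Phi_\tau<\varepsilon\}$. Proposition~\ref{prop:push} gives the required extension to $\tau\times[0,1]$.

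\medskip\noindent\emph{Step 4: a degree count.} From now on $\mu,w^1,\dots,w^r$ denote the coordinates of $s_1$. Subdivide the triangulation so finely that each of their entries varies by less than $1/(2n)$ on each simplex. At every vertex of the subdivision, select an element of largest weight in each class. For a simplex $\rho$ of the subdivision, let $A_i(\rho)\subseteq V_i$ consist of the elements selected at its vertices.

These elements have weight at least $1/(2n)$ throughout $\rho$. So they lie in $W_\tau$, where $\tau$ is the smallest original simplex containing $\rho$. By \eqref{eq:box} and the choice of $\varepsilon$,
\begin{equation}\label{eq:zero}
(z_\tau)_B(\sigma)=0\quad\text{for all boxes }B\subseteq A_1(\rho)\times\dots\times A_r(\rho)\text{ and all }\sigma\subseteq A_0(\rho).
\end{equation}

Let $J(\rho)\subseteq\J$ be the join of the discrete sets $A_1(\rho),\dots,A_r(\rho)$ with the complex of all subsets of $A_0(\rho)$ of size less than $m$. It has dimension at most $d-1$, so its image misses $\rho$. By the usual formulas for joins, $J(\rho)$ is $(d-2)$-connected, and $\tilde H_{d-1}(J(\rho))$ is spanned by the cycles $\Diamond_B*\partial\sigma$, with $B$ and $\sigma$ as in \eqref{eq:zero}. By \eqref{eq:wind}, every $(d-1)$-cycle in $J(\rho)$ therefore has winding number zero about the points of $\rho$.

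The complexes $J(\rho)$ increase with $\rho$ and are $(d-2)$-connected. So there is a continuous map $\psi$ from the $(d-1)$-skeleton of the subdivision to $\J$ with $\psi(\rho)\subseteq J(\rho)$. The vector
\[
\Gamma(p)=f(\psi(p))-p
\]
is nonzero on this skeleton. Let $\rho$ be a $d$-simplex, and let $p_0\in\rho$. On $\partial\rho$, the map $\Gamma$ is homotopic in $\R^d\setminus\{0\}$ to $f\circ\psi-p_0$, and so it has degree zero modulo $2$. Summing over all $\rho$, we find that $\Gamma$ has degree zero modulo $2$ on $\partial Q$.

However, $f\circ\psi$ takes its values in the interior of the convex set $Q$. So on $\partial Q$ the map $\Gamma$ is homotopic in $\R^d\setminus\{0\}$ to $p\mapsto p_1-p$, for an interior point $p_1$. This map has odd degree, a contradiction. \qed

\section{Concluding remarks}

Theorem~\ref{thm:ray} determines the ray-shooting constant exactly, but Theorem~\ref{thm:rainbow} leaves a gap of order $\sqrt d$. We pay a factor $(d/(d+1))^d$ for each of $d$ colours, while the upper bound $(d+1)!/(d+1)^{d+1}$ equals $\prod_{j=1}^d(j/(j+1))^j$. A gap of the same order separates Friedland's bound for permanents~\cite{Fri} from van der Waerden's. We expect the upper bound to be the truth. Proving this by our method would seem to require one model polynomial for all the colours together.

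We have not settled the $k$-centerpoint conjectures for $0<k<d-1$. Two rays from a point form a curve without ends, and the simplices that cross it an odd number of times satisfy (E). Two half-flats of higher dimension need not close up in this way, and we do not know what should replace (E) for them.

\end{document}
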